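\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cur}[1]{[\![#1]\!]}

\begin{document}

\title[A counterexample to Oh's classification conjecture]{Minimal Lagrangian surfaces with free boundary and a counterexample to Oh's classification conjecture}
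\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed embedded minimal Lagrangian surface in $\CP^2$ that is diffeomorphic to the connected sum of six projective planes. Thus Oh's classification conjecture, recently confirmed for orientable surfaces by Luo--Ma--Yin, is false. The surface is the double of a minimal Lagrangian surface with free boundary on three totally geodesic copies of $\RP^2$. We obtain it from an obstacle problem for the equation $\sigma_2(D^2u)=1$ in $\R^3$, and we deduce smoothness and embeddedness from the fact that its area is less than $4\pi$. Its lift to $S^5$ is an embedded special Legendrian surface of genus $13$. As an application, every $\CP^n$ with $n\ge2$ contains a closed embedded minimal Lagrangian submanifold whose fundamental group has a nonabelian free subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

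Let $\CP^2$ carry the Fubini--Study metric of holomorphic sectional curvature $4$, with K\"ahler form $\omega$, and let $\Sigma$ be a compact surface. An immersion $f:\Sigma\to\CP^2$ is minimal Lagrangian if
\[
 f^*\omega=0,\qquad \mathbf H_f=0\qquad\text{in }\Sigma,
\]
where $\mathbf H_f$ is the mean curvature vector. It has free boundary on a supporting surface $\cK$ if $f(\partial\Sigma)\subset\cK$ and its conormal is orthogonal to $\cK$. The basic closed examples are the totally geodesic $\RP^2$, of area $2\pi$, and the Clifford torus $\{|w_1|=|w_2|=|w_3|\}$. Through the Hopf map $\Pi:S^5\to\CP^2$, minimal Lagrangian surfaces correspond to special Lagrangian cones in $\C^3$, which model the isolated singularities of special Lagrangian threefolds \cite{HL82}.

Many immersed examples are known. Yau \cite{Yau} showed that minimal Lagrangian spheres are totally geodesic, while Castro--Urbano \cite{CU}, Haskins \cite{Haskins} and Carberry--McIntosh \cite{CM} found large families of tori. Haskins--Kapouleas \cite{HK} obtained surfaces of higher genus by gluing. Heller--Ouyang--Pedit \cite{HOP} used loop group methods to construct surfaces of large genus whose lifts to $S^5$ are embedded.

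Embeddedness in $\CP^2$ is much more restrictive. Oh, who developed the variational theory of Lagrangian submanifolds \cite{Oh93,Oh94}, conjectured that $\RP^2$ and the Clifford torus are the only closed embedded minimal Lagrangian surfaces in $\CP^2$; we refer to \cite{LMY} for the history of this classification conjecture. A closed orientable embedded Lagrangian surface in $\CP^2$ is a torus. Luo--Ma--Yin \cite{LMY} recently proved that an embedded minimal Lagrangian torus is congruent to the Clifford torus, which settles the orientable case. In the non-orientable case, Lagrangian embeddings of arbitrarily negative Euler characteristic exist \cite{Givental}. To our knowledge, no minimal one other than $\RP^2$ was known.

Free boundary problems offer a way to look for such surfaces, in the spirit of Lawson's reflection construction in $S^3$ \cite{Lawson}. Schoen \cite{Schoen} formulated Lagrangian variational problems with special Lagrangian or complex supports. S.~H.~Wang \cite{Wang} proposed reflecting Lagrangian area minimizers in $\CP^2$, and obtained closed surfaces that may have conical singularities. Gao--Wang--Zhu \cite{GWZ} determined the natural boundary conditions for Hamiltonian stationary Lagrangian surfaces on general supports, and proved bubble tree compactness under the homogeneous conditions. Their work is our starting point. We solve one such free boundary problem and show that its solution closes up to a counterexample to Oh's conjecture.

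There are two main obstacles. First, a Lagrangian area minimizer can have conical singularities and need not be minimal \cite{SW}, whereas an unconstrained minimizer need not be Lagrangian. We therefore solve a scalar obstacle problem, whose solution is automatically special Lagrangian away from the contact set. Second, the surface has no small parameter, so its regularity and embeddedness cannot be read off from an approximate solution. We obtain both from a strict area inequality that is built into the obstacle problem.

\subsection{An embedded minimal Lagrangian surface}

Our main result is the following. We write $\cA$ for area.

\begin{theorem}\label{thm:main}
There is a smooth closed embedded minimal Lagrangian surface $L\subset\CP^2$ that is diffeomorphic to the connected sum of six projective planes. In particular, $L$ is non-orientable and $\chi(L)=-4$. Moreover, $\cA(L)<4\pi$.
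\end{theorem}

Thus Oh's classification conjecture fails, and orientability cannot be dropped from the result of \cite{LMY}. We do not know whether there are infinitely many embedded examples, or whether $L$ is Hamiltonian stable.

\subsection{The special Legendrian lift and the free boundary problem}

Coordinate indices are taken modulo $3$. The supports are given by the Lagrangian planes
\begin{equation}\label{eq:mirrors}
 M_j=\bigl\{w\in\C^3:\ w_j\in e^{\pi\ii/6}\R,\ w_{j+1}\in e^{\pi\ii/3}\R,\ w_{j+2}\in\ii\R\bigr\},\qquad j=1,2,3.
\end{equation}
Each $\cK_j=\Pi(M_j\cap S^5)$ is a totally geodesic Lagrangian copy of $\RP^2$. Let $\Z_6$ be the group of sixth roots of unity, acting on $\C^3$ by scalars.

\begin{theorem}\label{thm:lift}
There is a smooth closed connected embedded special Legendrian surface $\widetilde L\subset S^5$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
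\item The surface $\widetilde L$ is invariant under $\Z_6$, and each Hopf fiber meets it in at most one $\Z_6$-orbit. Moreover, $\cA(\widetilde L)<24\pi$.
\item The genus of $\widetilde L$ is $13$, and $w\mapsto-w$ reverses its orientation.
\item The surface $\widetilde L$ is the union of six congruent copies of a smooth compact surface $\overline\Sigma$ of genus zero with six boundary circles. Two of these circles lie on each $M_j$, and $\overline\Sigma$ meets $M_j$ orthogonally along them.
\end{enumerate}
\end{theorem}

The surface in Theorem~\ref{thm:main} is $L=\Pi(\widetilde L)$. One half of it, $\Pi(\overline\Sigma)$, is a projective plane with three holes that has free boundary on $\cK_1$, $\cK_2$ and $\cK_3$. Since its mean curvature $1$-form vanishes, it satisfies the homogeneous boundary conditions of \cite[Theorem~1.2]{GWZ}.

\subsection{Application to higher dimensions}

A standard product construction carries the example to every dimension.

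\begin{coro}\label{coro:higher}
For every $n\ge2$, there is a closed connected embedded minimal Lagrangian submanifold of $\CP^n$ whose fundamental group contains a nonabelian free group.
\end{coro}

Orbits of compact groups have virtually abelian fundamental group, so these submanifolds are not even homotopy equivalent to homogeneous examples.

\subsection{Organization of the paper}

Section~\ref{sec:outline} describes the strategy. Section~\ref{sec:prelim} introduces the reflection group and the class of subsolutions. In Section~\ref{sec:obstacle}, we solve the obstacle problem and establish the estimates. In Section~\ref{sec:reflection}, we construct the special Lagrangian cone and prove that its link is smooth. In Section~\ref{sec:proofs}, we determine the topology of the link and prove the results stated above.

\section{Outline of the proofs}\label{sec:outline}

\subsection{The obstacle problem}

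Reflecting the plane $e^{\pi\ii/6}\R^3$ repeatedly across the planes $M_j$ produces six special Lagrangian planes. They project to two copies of $\RP^2$, of total area $4\pi$, which cross at the three coordinate points. At each crossing the angles are $\pi/3$ and $2\pi/3$, so a Lawlor neck \cite{Lawlor} fits there. Opening all three necks gives Euler characteristic $1+1-6=-4$. This picture is only a guide, and no gluing enters the proof.

We look for one sheet of the cone as the gradient graph of a $2$-homogeneous function $u$ on $\R^3$. In our coordinates the special Lagrangian equation is $\sigma_2(D^2u)=1$. This is the critical phase, at which the subsolutions form a convex set \cite{Yuan06}. The planes $M_j$ are limits of gradient graphs of quadratic forms. We take the largest subsolution lying below these forms, following Perron's method for such equations \cite{HL09}. Away from the contact set its graph is special Lagrangian, and over the contact set its graph lies in the approximating planes. A different use of an obstacle problem for the special Lagrangian equation appears in Mooney--Savin \cite{MS}.

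The plane $e^{\pi\ii/6}\R^3$ is a trivial solution. Lemma~\ref{lem:sub} shows that it is not the largest one. The proof uses a solution of the linearized equation with logarithmic poles, as in linearized doubling \cite{Kapouleas}.

\subsection{Reflection and the area bound}

Proposition~\ref{prop:uniform} gives a uniform lower bound for the Hessians. After a linear change of coordinates, similar to the Lewy rotation in \cite{Yuan02}, the graphs therefore converge to a Lipschitz graph $\Gamma$. We add the six reflected copies of $\Gamma$ with alternating signs. The parts lying in the reflecting planes cancel, and a special Lagrangian cycle remains. This step requires no regularity of the free boundary.

By Lemma~\ref{lem:area}, a weighted integral of the calibration decreases along increasing paths of subsolutions. Hence the area in $\CP^2$ is strictly less than $4\pi$. The Li--Yau type inequality of Montiel--Urbano \cite{LiYau,MU}, which we prove for varifolds in Lemma~\ref{lem:density}, then rules out singular points and double points. Finally, a monotonicity property of $u$ shows that the contact set has six contractible components, which determines the topology.

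\section{Preliminaries}\label{sec:prelim}

\subsection{Special Lagrangian graphs}

Write $w=x+\ii y\in\C^3$, and set
\[
 \Omega=-\ii\,dw_1\wedge dw_2\wedge dw_3.
\]
The form $\re\Omega$ is a calibration. It calibrates exactly the oriented Lagrangian planes on which $\Omega$ is real and positive \cite{HL82}. An oriented surface in $S^5$ is \emph{special Legendrian} if the cone over it is calibrated by $\re\Omega$. Such a surface is minimal and horizontal, and $\Pi$ restricts to an isometric minimal Lagrangian immersion of it.

For $u\in C^{1,1}(\R^3)$, let $\Gamma_u=\{x+\ii\nabla u(x)\}$, oriented by $x$. This graph is Lagrangian. Expanding $\det(I+\ii D^2u)$ gives
\begin{equation}\label{eq:Omega}
 \Omega|_{\Gamma_u}=(\sigma_1-\sigma_3)(D^2u)\,dx+\ii\bigl(\sigma_2(D^2u)-1\bigr)\,dx
\end{equation}
almost everywhere, where $\sigma_l$ is the $l$th elementary symmetric function of the eigenvalues. With $|A|$ the Frobenius norm of a symmetric matrix $A$, define the closed convex set
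\[
 \cF=\{A:\tr A>0,\ \sigma_2(A)\ge1\}=\bigl\{A:\tr A\ge\sqrt{2+|A|^2}\bigr\}.
\]
Put
\[
 u_0(x)=\frac{|x|^2}{2\sqrt3},\qquad A_0=D^2u_0=\frac1{\sqrt3}I\in\partial\cF,\qquad \Gamma_{u_0}=e^{\pi\ii/6}\R^3.
\]
On the connected set $\partial\cF$ we have $\sigma_2=1$, so $|\sigma_1-\sigma_3|=|\det(I+\ii A)|\ne0$. Evaluating at $A_0$ shows that $\sigma_1-\sigma_3>0$ there. Hence the tangent plane of $\Gamma_u$ is calibrated wherever $D^2u\in\partial\cF$.

\subsection{The reflection group}\label{subsec:group}

Let $R_j$ be the antilinear isometric involution with fixed set $M_j$:
\[
 (R_jw)_j=e^{\pi\ii/3}\overline w_j,\qquad (R_jw)_{j+1}=e^{2\pi\ii/3}\overline w_{j+1},\qquad (R_jw)_{j+2}=-\overline w_{j+2}.
\]
Let $s_j$ change the sign of $w_j$, let $E$ be the group of order $8$ generated by $s_1,s_2,s_3$, and put $\zeta=e^{2\pi\ii/3}$. Direct computation gives
\[
 R_{j+1}R_j=\zeta s_{j+1}s_{j+2},\qquad R_j\zeta R_j=\zeta^{-1}.
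\]
Let $G$ be the group generated by $E$ and $R_1,R_2,R_3$. Then $E$ is central in $G$, and $G/E$ has six elements, represented by $1,\zeta,\zeta^2,R_1,R_2,R_3$. The group $G$ contains $\Z_6$ and preserves each complex coordinate axis. There is a homomorphism $\epsilon:G\to\{\pm1\}$ such that
\[
 \gamma^*\re\Omega=\epsilon(\gamma)\re\Omega,\qquad \epsilon(s_j)=\epsilon(R_j)=-1,\qquad\epsilon(\zeta)=1.
\]
In particular, $\re\Omega$ vanishes on $M_j$.

We call the nine planes $\zeta^lM_j$ \emph{mirrors}. They are permuted by $G$, and $\zeta^lM_j$ is the fixed set of $\zeta^lR_j\zeta^{-l}$. The phases of $M_j$ and $M_{j+1}$ differ by $(-\pi/3,\pi/6,\pi/6)$, up to cyclic order. None of these numbers is a multiple of $\pi$, and only one is a multiple of $\pi/3$. Consequently,
\begin{equation}\label{eq:intersections}
 M_j\cap M_{j+1}=\{0\},\quad\text{and two distinct mirrors meet only inside a coordinate axis.}
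\end{equation}

\subsection{Admissible functions}\label{subsec:admissible}

By the Cauchy--Schwarz inequality, $A\in\cF$ if and only if
\[
 \tr\bigl((I-B)A\bigr)\ge\sqrt{2(1-|B|^2)}\qquad\text{for all symmetric $B$ with }|B|<1.
\]
Each matrix $I-B$ is positive definite.

\begin{definition}
An upper semicontinuous function $v$ is \emph{admissible} if, for each such $B$, it is a subsolution of
\[
 \tr\bigl((I-B)(A_0+D^2v)\bigr)=\sqrt{2(1-|B|^2)}.
\]
That is, $v$ becomes subharmonic after subtracting a quadratic solution and making the linear change of variables that turns the operator into the Laplacian.
\end{definition}

The following facts come from the classical theory of subharmonic functions \cite[Chapter~III]{Hormander}, applied for each $B$. Admissibility is a local property. It is preserved by translations, orthogonal maps, the scalings $v\mapsto t^{-2}v(t\,\cdot)$, addition of constants, convex combinations and finite maxima. The upper semicontinuous regularization of the supremum of a locally uniformly bounded above family of admissible functions is admissible. A $C^{1,1}$ function $v$ is admissible if and only if $A_0+D^2v\in\cF$ almost everywhere. Finally, taking $B=I/3$ shows that admissible functions are subharmonic.

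\subsection{Calibrated currents}\label{subsec:currents}

We write $\cur{\Gamma}$ for the current of an oriented Lipschitz submanifold and $\|S\|$ for the mass measure of a current $S$. We use the following standard results; see \cite{HL82,Simon}.

A calibrated integral current without boundary is area minimizing, hence stationary. Its density $\Theta$ exists and is at least $1$ at every point of its support. If $\Theta(q)=1$, then Allard's theorem shows that near $q$ it is a smooth embedded submanifold of multiplicity one. If the current is a three-dimensional cone and $q\ne0$, then every tangent cone at $q$ is the product of a line and a two-dimensional area minimizing cone without boundary. The latter is a sum of planes with integer multiplicities \cite{Morgan}, so $\Theta(q)$ is an integer.

\section{Estimates for the obstacle problem}\label{sec:obstacle}

In this section, we solve a sequence of obstacle problems and obtain estimates that are uniform along the sequence. For integers $k\ge1$, set
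\[
 q_{j,k}(x)=\frac{x_{j+1}^2}{\sqrt3}+kx_{j+2}^2,\qquad q_k=\min_{j}q_{j,k}.
\]
Then $0\le q_1\le q_k\le q_{k+1}$, and $q_k$ vanishes exactly on the coordinate axes. The gradient graph of $u_0+q_{j,k}$ is a plane $M_{j,k}$ with slopes $1/\sqrt3$, $\sqrt3$ and $1/\sqrt3+2k$. Thus $M_{j,k}\to M_j$ as $k\to\infty$.

\subsection{A strict subsolution}

\begin{lemma}\label{lem:sub}
There are $\delta>0$ and an admissible $2$-homogeneous function $\underline v$, smooth away from the origin, such that
\[
 \underline v\le q_1-\delta|x|^2,\qquad \underline v(1,1,1)>0.
\]
\end{lemma}

\begin{proof}
Away from the coordinate axes, define
\[
 \phi(x)=5|x|^2+\sum_{j=1}^3\bigl(3x_j^2-|x|^2\bigr)\log\bigl(|x|^2-x_j^2\bigr).
\]
The coefficients of the logarithms sum to zero, so $\phi$ is $2$-homogeneous. With $\rho^2=x_2^2+x_3^2$, both $2x_1^2-\rho^2$ and $\log\rho^2$ are harmonic, and hence
\[
 \Delta\bigl((2x_1^2-\rho^2)\log\rho^2\bigr)=2(-2\rho)(2/\rho)=-8.
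\]
Therefore $\Delta\phi=30-24=6$ off the axes. Since $\phi\to-\infty$ at the nonzero points of the axes, $\phi-|x|^2$ is subharmonic on $\R^3\setminus\{0\}$. Also $\phi(1,1,1)=15$.

Average the functions $\phi(Ox)$, $O\in SO(3)$, against a smooth probability density supported near the identity. The result $\phi^*$ is $2$-homogeneous and smooth away from the origin. It satisfies $\Delta\phi^*\ge6$, is negative at the six points $\pm e_j$, and is positive at $(1,1,1)$.

Set $\underline v=\eta\phi^*$. Since $D^2\phi^*$ is bounded, for small $\eta>0$ the matrix $A_0+D^2\underline v$ has positive trace and
\[
 \sigma_2(A_0+D^2\underline v)=1+\frac{2\eta}{\sqrt3}\Delta\phi^*+\eta^2\sigma_2(D^2\phi^*)\ge1.
\]
Thus $\underline v$ is admissible. On $S^2$, we have $\underline v<0\le q_1$ in a fixed neighborhood of the points $\pm e_j$, and $q_1$ has a positive minimum outside it. For small $\eta$ this gives $\underline v<q_1$ on $S^2$.
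\end{proof}

\subsection{The largest subsolution}

The supremum of all admissible functions $v\le q_k$ on $\R^3$ has an admissible upper semicontinuous regularization, which still lies below $q_k$. Hence there is a largest admissible function $v_k\le q_k$. Put $u_k=u_0+v_k$.

\begin{prop}\label{prop:perron}
The functions $v_k$ have the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The function $v_k$ is $2$-homogeneous and even in each variable, and $\max(0,\underline v)\le v_k\le v_{k+1}$.
\item We have $v_k\in C^{1,1}(\R^3)$.
\item Outside $M_{1,k}\cup M_{2,k}\cup M_{3,k}$, the graph $\Gamma_{u_k}$ is calibrated by $\re\Omega$ almost everywhere.
\item The function $v_k$ is nondecreasing in each $|x_j|$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from maximality, Lemma~\ref{lem:sub}, and the invariance of the problem under scalings and sign changes.

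For (ii), note that $q_k$ is a minimum of quadratic forms with Hessians at most $2kI$. Hence, for every $h\in\R^3$, the admissible function
\[
 \tfrac12\bigl(v_k(x+h)+v_k(x-h)\bigr)-k|h|^2
\]
lies below $q_k$, and therefore below $v_k$. Thus $D^2v_k\le2kI$ in distributions. Together with $\Delta v_k\ge0$, this gives $D^2v_k\ge-4kI$, and (ii) follows.

For (iii), suppose first that $v_k(x^0)=q_{j,k}(x^0)$. Since $v_k\le q_{j,k}$, the gradients agree at $x^0$, so the corresponding point of the graph lies in $M_{j,k}$. Now let $v_k(x^0)<q_k(x^0)$, and suppose that $v_k$ has a second-order Taylor polynomial $P$ at $x^0$ with $A_0+D^2P$ in the interior of $\cF$. For small $\eta>0$, the polynomial
\[
 P_r(x)=P(x)+\eta\bigl(r^2/2-|x-x^0|^2\bigr)
\]
is admissible. For small $r$, it satisfies $P_r<q_k$ on $B_r(x^0)$ and $P_r<v_k$ near $\partial B_r(x^0)$. Replacing $v_k$ by $\max(v_k,P_r)$ in this ball contradicts maximality. Hence $D^2u_k\in\partial\cF$ almost everywhere on $\{v_k<q_k\}$, which proves (iii).

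For (iv), it suffices to treat $j=1$. Define the continuous function
\[
 \widetilde v(x)=\max_{|s|\le|x_1|}v_k(s,x_2,x_3).
\]
Since $q_k$ is nondecreasing in $|x_1|$, we have $v_k\le\widetilde v\le q_k$. If $x_1^0>0$, then by evenness $\widetilde v(x^0)=v_k(x^0-te_1)$ for some $t\in[0,x_1^0]$. For $x$ near $x^0$ we have $|x_1-t|\le x_1$, so $v_k(x-te_1)\le\widetilde v(x)$. Thus an admissible function touches $\widetilde v$ from below at $x^0$. The case $x_1^0<0$ is symmetric, and for $x_1^0=0$ the function $v_k$ itself touches $\widetilde v$ from below. Hence $\widetilde v$ satisfies the local submean inequality for each operator in Subsection~\ref{subsec:admissible}, and it is admissible. Maximality gives $\widetilde v=v_k$.
\end{proof}

\subsection{Uniform gradient and Hessian bounds}

The upper Hessian bound just obtained degenerates as $k\to\infty$. Homogeneity allows us to keep a lower bound.

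\begin{prop}\label{prop:uniform}
There is a constant $C$, independent of $k$, such that
\[
 0\le v_k\le C|x|^2,\qquad|\nabla v_k|\le C|x|,\qquad D^2u_k\ge-CI\quad\text{a.e.}
\]
\end{prop}

\begin{proof}
All constants below are independent of $k$. Let $Q=S^2\cap\{x_1,x_2,x_3>0\}$, with outward conormal $\nu$, and let $Y=x_1x_2x_3$. Then $\Delta_{S^2}Y=-12Y$ and $Y=0$ on $\partial Q$. Subharmonicity and homogeneity give $\Delta_{S^2}v_k+6v_k\ge0$. Green's formula yields
\[
 0\le\int_Q(\Delta_{S^2}v_k+6v_k)Y=-6\int_Qv_kY+\int_{\partial Q}v_k|\partial_\nu Y|.
\]
The obstacle gives
\begin{equation}\label{eq:thin}
 0\le v_k\le x_{j+1}^2/\sqrt3\qquad\text{on }\{x_{j+2}=0\},
\end{equation}
so $\int_Qv_kY\le C$. By homogeneity, $\int_{[1,2]^3}v_k\le C$. Proposition~\ref{prop:perron}(iv) then gives $v_k\le C$ on $[-1,1]^3$, which proves the first estimate.

The function $v_k-(x_{j+1}^2-x_{j+2}^2)/\sqrt3$ is subharmonic, at most $C$ on $B_2$, and nonpositive on $\{x_{j+2}=0\}$. Comparison with a harmonic function on each half ball bounds it by $C_1|x_{j+2}|$ on $\overline B_1$, for some $C_1\ge1$. By homogeneity,
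\[
 v_k\le\widehat q_k:=\min_j\Bigl(\frac{x_{j+1}^2}{\sqrt3}+\min\bigl(kx_{j+2}^2,\,C_1|x||x_{j+2}|\bigr)\Bigr).
\]
We have $q_1\le\widehat q_k\le q_k$. Where the inner minimum equals $kx_{j+2}^2\ne0$, we have $k|x_{j+2}|\le C_1|x|$. Hence $|\nabla\widehat q_k|\le C|x|$ almost everywhere.

For $|h|<1$, consider the admissible function
\[
 v^h(x)=(1-|h|)v_k(x+h)+|h|\underline v(x)-C_2|h|.
\]
Lemma~\ref{lem:sub} and the gradient bound for $\widehat q_k$ give
\[
 v^h(x)\le\widehat q_k(x)+|h|\bigl(C(1+|x|)-\delta|x|^2-C_2\bigr)\le q_k(x)
\]
for all $x$, if $C_2$ is large. Thus $v^h\le v_k$, that is,
\[
 v_k(x+h)-v_k(x)\le|h|\bigl(v_k(x+h)-\underline v(x)+C_2\bigr).
\]
This bounds $\nabla v_k$ on $\overline B_1$ and proves the second estimate.

Finally, at almost every $x$ the matrix $A=D^2u_k(x)$ lies in $\cF$ and satisfies $Ax=\nabla u_k(x)$. Thus $|Ax|\le C|x|$, and some eigenvalue of $A$ has modulus at most $C$. Order the eigenvalues as $\lambda_1\ge\lambda_2\ge\lambda_3$. Since $\tr A>|A|\ge\lambda_1$, we have $\lambda_2+\lambda_3>0$. If $\lambda_3<0$, it is therefore the eigenvalue of least modulus, and $\lambda_3\ge-C$.
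\end{proof}

\subsection{The strict area inequality}

Let $\psi(w)=e^{-|w|^2/2}$. For a $2$-homogeneous $u\in C^{1,1}(\R^3)$, define
\[
 \mathcal I(u)=\int_{\Gamma_u}\psi\re\Omega.
\]
Since $\Gamma_{u_0}$ is a calibrated plane, $\mathcal I(u_0)=(2\pi)^{3/2}$.

\begin{lemma}\label{lem:area}
We have $\mathcal I(u_{k+1})\le\mathcal I(u_k)<\mathcal I(u_0)$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Let $u,\varphi\in C^{1,1}(\R^3)$ be $2$-homogeneous, and put $u^t=u+t\varphi$. We claim that
\begin{equation}\label{eq:variation}
 \mathcal I(u+\varphi)-\mathcal I(u)=-2\int_0^1\!\!\int_{\R^3}\varphi\,\bigl(\sigma_2(D^2u^t)-1\bigr)\,e^{-(|x|^2+|\nabla u^t|^2)/2}\,dx\,dt.
\end{equation}
Smoothing on $S^2$ keeps the Hessians bounded and makes them converge almost everywhere. By dominated convergence, we may therefore assume that $u$ and $\varphi$ are smooth away from the origin.

The graphs $\Gamma_{u^t}$ move with velocity $V=\ii\nabla\varphi$. For a tangent vector $e=\xi+\ii D^2u^t\xi$, we have $\langle V,\ii e\rangle=\nabla\varphi\cdot\xi$. Thus the normal part of $V$ is $\ii Z$, where $Z$ is the gradient of $\varphi$ regarded as a function on $\Gamma_{u^t}$. Cartan's formula and Stokes' theorem give
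\[
 \frac{d}{dt}\mathcal I(u^t)=\int_{\Gamma_{u^t}}\iota_{\ii Z}(d\psi\wedge\re\Omega).
\]
Here the tangential part of $V$ contributes nothing, and the boundary terms at the origin and at infinity vanish. Since $\Gamma_{u^t}$ is a cone, the position vector $w$ is tangent to it. Hence $d\psi(\ii Z)=0$, and homogeneity gives $d\psi(Z)=-\psi\langle w,Z\rangle=-2\psi\varphi$. Moreover, $\iota_{\ii Z}\re\Omega=-\iota_Z\im\Omega$. On $\Gamma_{u^t}$ the integrand therefore equals
\[
 d\psi\wedge\iota_Z\im\Omega=d\psi(Z)\im\Omega=-2\psi\varphi\im\Omega.
\]
Together with \eqref{eq:Omega}, this proves \eqref{eq:variation}.

Apply \eqref{eq:variation} with $u=u_k$ and $\varphi=u_{k+1}-u_k\ge0$, for $k\ge0$. Convexity of $\cF$ gives $\sigma_2(D^2u^t)\ge1$, so $\mathcal I(u_{k+1})\le\mathcal I(u_k)$. Suppose that equality holds for $k=0$. Then, for almost every $x$ with $v_1(x)>0$ and almost every $t\in[0,1]$,
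\[
 0=\sigma_2(A_0+tD^2v_1)-1=\frac{2t}{\sqrt3}\Delta v_1+t^2\sigma_2(D^2v_1).
\]
Thus $\Delta v_1=\sigma_2(D^2v_1)=0$, and so $D^2v_1=0$, almost everywhere on $\{v_1>0\}$. The Hessian also vanishes almost everywhere on $\{v_1=0\}$. Hence $v_1\equiv0$, contradicting $v_1(1,1,1)\ge\underline v(1,1,1)>0$.
\end{proof}

\section{Reflection and regularity}\label{sec:reflection}

In this section, we pass to the limit in $k$, form a special Lagrangian cone by reflection, and prove that its link is smooth. By Lemma~\ref{lem:area} and the nonnegativity established in Lemma~\ref{lem:limit} below, the number
\begin{equation}\label{eq:m}
 m=(2\pi)^{-3/2}\lim_{k\to\infty}\mathcal I(u_k)
\end{equation}
is finite and satisfies $m<1$.

\subsection{The limiting graph}

By Propositions~\ref{prop:perron} and~\ref{prop:uniform}, the functions $v_k$ increase locally uniformly to a $2$-homogeneous semiconvex function $v$. It is even in each variable and nondecreasing in each $|x_j|$, and it satisfies \eqref{eq:thin}. Its subdifferential $\partial v(x)$ is a nonempty compact convex subset of $\{|p|\le C|x|\}$. Put $u=u_0+v$ and
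\[
 \Gamma=\{x+\ii y:\ y\in\partial u(x)\}.
\]

We parametrize $\Gamma$ by Minty's method; see \cite{AA}. Choose $a$ so that each $\Phi_k=u_k+a|x|^2/2$ satisfies $D^2\Phi_k\ge I$. Then $\nabla\Phi_k$ is an orientation preserving bi-Lipschitz homeomorphism of $\R^3$, with $1$-Lipschitz inverse $J_k$. The point $J_k(\xi)$ minimizes $\Phi_k(x)-\xi\cdot x$. Hence $J_k$ converges locally uniformly to the corresponding map $J$ for $u+a|x|^2/2$. The uniformly Lipschitz maps
\[
 F_k(\xi)=J_k(\xi)+\ii\bigl(\xi-aJ_k(\xi)\bigr)
\]
parametrize $\Gamma_{u_k}$, and their limit $F$ parametrizes $\Gamma$. All of them are $1$-homogeneous and have the linear map $x+\ii y\mapsto ax+y$ as a left inverse. Thus $F$ is bi-Lipschitz, and $\cur\Gamma=F_\#\cur{\R^3}$ is an integral current of multiplicity one satisfying
\begin{equation}\label{eq:Gamma}
 \partial\cur\Gamma=0,\qquad\cur{\Gamma_{u_k}}\rightharpoonup\cur\Gamma,\qquad s_\#\cur\Gamma=\epsilon(s)\cur\Gamma\quad(s\in E).
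\end{equation}
The link $\Lambda=\Gamma\cap S^5$ is homeomorphic to $S^2$.

Let $D_j$ be the restriction of $\cur\Gamma$ to $M_j$, and let $T$ be its restriction to $U=\C^3\setminus(M_1\cup M_2\cup M_3)$. By \eqref{eq:intersections},
\[
 \cur\Gamma=T+D_1+D_2+D_3.
\]
Each of the four summands satisfies the last identity in \eqref{eq:Gamma}. Also $T\ne0$, since the points of $\Gamma$ over $x=(1,1,1)$ lie in $U$.

\begin{lemma}\label{lem:limit}
The cone $T$ is calibrated by $\re\Omega$, and its link has area $4\pi m$.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(U)$ be nonnegative. For large $k$, its support misses the planes $M_{j,k}$. Proposition~\ref{prop:perron}(iii) and lower semicontinuity of mass give
\[
 \int\varphi\,d\|T\|\le\lim_{k\to\infty}\int_{\Gamma_{u_k}}\varphi\re\Omega=T(\varphi\re\Omega)\le\int\varphi\,d\|T\|.
\]
Thus $T$ is calibrated. At almost every point of $\Gamma\cap M_j$, the tangent plane of $\Gamma$ is $M_j$, on which $\re\Omega$ vanishes. The uniform bi-Lipschitz bounds for $F_k$ control the Gaussian tails, so
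\[
 \int\psi\,d\|T\|=\int_\Gamma\psi\re\Omega=\lim_{k\to\infty}\mathcal I(u_k)=(2\pi)^{3/2}m.
\]
For a three-dimensional cone, the left side is $(2\pi)^{3/2}/(4\pi)$ times the area of the link.
\end{proof}

\subsection{The reflected cycle}

Define
\[
 S=\sum_{\gamma E\in G/E}\epsilon(\gamma)\,\gamma_\#\cur\Gamma.
\]
By \eqref{eq:Gamma}, the summands do not depend on the coset representatives. The current $S$ is an integral cone with $\partial S=0$, and
\begin{equation}\label{eq:equivariance}
 \gamma_\#S=\epsilon(\gamma)S\qquad(\gamma\in G).
\end{equation}

\begin{prop}\label{prop:cycle}
The cone $S$ is calibrated by $\re\Omega$, and
\begin{equation}\label{eq:mass}
 \|S\|=\sum_{\gamma E\in G/E}\|\gamma_\#T\|.
\end{equation}
In particular, its link has area $24\pi m<24\pi$, counted with multiplicity.
\end{prop}

\begin{proof}
The rectifiable current $D_j$ is carried by the fixed set of $R_j$, so $(R_j)_\#D_j=D_j$. Since $\epsilon(R_j)=-1$, the contributions of $D_j$ from the cosets $\gamma E$ and $\gamma R_jE$ cancel. Therefore
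\[
 S=\sum_{\gamma E\in G/E}\epsilon(\gamma)\,\gamma_\#T.
\]
Each summand is calibrated by $\re\Omega$, by Lemma~\ref{lem:limit} and the definition of $\epsilon$. A sum of calibrated currents is calibrated, and the mass measures add.
\end{proof}

\subsection{Density bound and smoothness}

Let $\widetilde L=\spt S\cap S^5$, and let $\mu$ be the area measure of the link of $S$. The link is a stationary integral varifold in $S^5$. At almost every point $w$, an orthonormal basis $e_1,e_2$ of its tangent plane forms a unitary basis of $\C^3$ together with $w$, because the tangent plane of the cone is Lagrangian. The density of $\mu$ at a point equals the density $\Theta$ of $S$ there.

\begin{lemma}\label{lem:density}
If $p_1,\dots,p_N$ are distinct points on one Hopf fiber, then
\[
 \sum_{l=1}^N\Theta(p_l)\le\frac{\mu(S^5)}{2\pi}.
\]
\end{lemma}

\begin{proof}
Using the Hermitian product, put $z=(w,p_1)$, $a_j=(e_j,p_1)$ and $f(w)=1-|z|^2$. Then $|a_1|^2+|a_2|^2=f$. Differentiating along the great circles $w\cos t+e_j\sin t$ gives
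\[
 \sum_{j=1}^2\nabla^2f(e_j,e_j)=4-6f,\qquad\sum_{j=1}^2df(e_j)^2=4\sum_{j=1}^2\bigl(\re(\overline za_j)\bigr)^2\le4f(1-f),
\]
where $\nabla$ is the connection of $S^5$. For $\eta>0$, the tangential divergence of $\nabla\log(f+\eta)$ is therefore at least
\[
 \frac{4-6f}{f+\eta}-\frac{4f(1-f)}{(f+\eta)^2}\ge-2+\frac{\eta(4-2f)}{(f+\eta)^2}.
\]
Stationarity gives
\[
 2\mu(S^5)\ge\int\frac{\eta(4-2f)}{(f+\eta)^2}\,d\mu.
\]
The integrand is nonnegative, and $f(w)\le|w-p_l|^2$ for every $l$. Choose $r<1$ so that the balls $B_r(p_l)$ are disjoint. The definition of density gives
\[
 \lim_{\eta\to0}\int_{B_r(p_l)}\frac{\eta}{(|w-p_l|^2+\eta)^2}\,d\mu=\pi\Theta(p_l).
\]
Hence $2\mu(S^5)\ge(4-2r^2)\pi\sum_l\Theta(p_l)$, and we let $r\to0$.
\end{proof}

\begin{prop}\label{prop:smooth}
The set $\widetilde L$ is a smooth closed embedded special Legendrian surface, and $S$ is the cone over it with multiplicity one. Each Hopf fiber meets $\widetilde L$ in at most one $\Z_6$-orbit. An element $\gamma\in G$ preserves the orientation of $\widetilde L$ if and only if $\epsilon(\gamma)=1$.
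\end{prop}

\begin{proof}
By Proposition~\ref{prop:cycle} and Lemma~\ref{lem:density}, the densities on a Hopf fiber sum to at most $12m<12$. The measure $\mu$ is $\Z_6$-invariant, and every orbit has six points. Since $\Theta\ge1$ on $\widetilde L$, a fiber contains at most one orbit, and $\Theta<2$ on $\widetilde L$. By Subsection~\ref{subsec:currents}, $\Theta$ is an integer, so it equals $1$, and Allard's theorem gives smoothness. The last assertion follows from \eqref{eq:equivariance}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In this section, we first describe the contact set and then assemble $\widetilde L$ from six sheets. Put
\[
 K_j=\Lambda\cap M_j,\qquad\Sigma=\Lambda\setminus(K_1\cup K_2\cup K_3).
\]
The compact sets $K_j$ are pairwise disjoint by \eqref{eq:intersections}.

\subsection{The contact set}

\begin{lemma}\label{lem:contact}
Each $K_j$ has two components. They are contractible and are interchanged by $w\mapsto-w$. Every point of $\Lambda$ on the $w_j$-axis belongs to $K_j$. The open surface $\Sigma$ is connected and has first Betti number $5$, so $\chi(\Sigma)=-4$.
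\end{lemma}

\begin{proof}
We take $j=1$, the other cases being identical. Set
\[
 \mathcal C=\{x:\ x_3=0,\ v(x)=x_2^2/\sqrt3\}.
\]
A point of $\Gamma$ has the form $x+\ii(x/\sqrt3+p)$ with $p\in\partial v(x)$. It lies in $M_1$ if and only if
\begin{equation}\label{eq:inM}
 x_3=0,\qquad p_1=0,\qquad p_2=2x_2/\sqrt3.
\end{equation}
Homogeneity gives $p\cdot x=2v(x)$, so \eqref{eq:inM} implies $x\in\mathcal C$. Conversely, if $x\in\mathcal C$, then by \eqref{eq:thin} the function $x_2^2/\sqrt3$ touches the restriction of $v$ to $\{x_3=0\}$ from above at $x$. Hence every $p\in\partial v(x)$ satisfies \eqref{eq:inM}. Thus $\Gamma\cap M_1$ is exactly the part of $\Gamma$ lying over $\mathcal C$.

The function $v$ vanishes on the coordinate axes. Hence the closed cone $\mathcal C$ contains the $x_1$-axis, which proves the assertion about axis points, and it does not contain $e_2$. By \eqref{eq:thin} and monotonicity in $|x_1|$, increasing $|x_1|$ preserves membership in $\mathcal C$. Since $v$ is even in each variable, it follows that
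\[
 \mathcal C=\{x_3=0,\ |x_2|\le\kappa|x_1|\}\qquad\text{for some }\kappa\in[0,\infty).
\]
For $x=(1,t,0)\in\mathcal C$, the possible values of $p_3$ form an interval $[-c(t),c(t)]$ with $c(t)\ge0$, because $\partial v(x)$ is convex and $v$ is even in $x_3$. Since $\partial v(0)=\{0\}$, every point of $K_1$ has $x_1\ne0$. The part of $K_1$ with $x_1>0$ is therefore homeomorphic to the compact set
\[
 \{(t,p_3):\ |t|\le\kappa,\ |p_3|\le c(t)\},
\]
which is contractible. The part with $x_1<0$ is its image under $w\mapsto-w$.

Thus $\Sigma$ is the complement of six disjoint compact contractible sets in the sphere $\Lambda$. Alexander duality, with \v Cech cohomology, shows that $\Sigma$ is connected and that $H_1(\Sigma;\Z)=\Z^5$.
\end{proof}

\subsection{The six sheets}

We call the sets $\gamma\Sigma$, for $\gamma E\in G/E$, the \emph{sheets}. Let $\mathcal Z$ be the intersection of $\widetilde L$ with the union of the nine mirrors.

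\begin{lemma}\label{lem:sheets}
The six sheets are pairwise disjoint open subsets of $\widetilde L$, and their union is $\widetilde L\setminus\mathcal Z$. The set $\mathcal Z$ is a finite disjoint union of smoothly embedded circles. The sheets on the two sides of each circle are distinct and are interchanged by the reflection in the mirror containing it.
\end{lemma}

\begin{proof}
Since $\Gamma$ is a bi-Lipschitz image of $\R^3$, we have $\spt T\cap S^5=\overline\Sigma$. By \eqref{eq:mass}, $\widetilde L$ is the union of the sets $\gamma\overline\Sigma$. In particular, the union of the sheets is dense in $\widetilde L$. Each sheet is a topological surface contained in $\widetilde L$, so it is open by invariance of domain. If two sheets belonging to different cosets met, then \eqref{eq:mass} would give multiplicity at least $2$ on a nonempty open subset of $\widetilde L$. This contradicts Proposition~\ref{prop:smooth}.

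An antilinear element of $G$ does not belong to $E$, so it maps each sheet to a different sheet. Hence
\begin{equation}\label{eq:nofixed}
 \text{no antilinear element of $G$ fixes a point of a sheet.}
\end{equation}
In particular, $\mathcal Z$ is disjoint from the sheets. Conversely, $\overline\Sigma\setminus\Sigma\subset K_1\cup K_2\cup K_3$, so every point of $\widetilde L$ outside the sheets lies in a mirror.

The reflection in a mirror restricts to an orientation reversing isometric involution of $\widetilde L$. Its fixed set is therefore a finite disjoint union of circles, and it interchanges the two sides of each circle. It remains to show that circles from different mirrors are disjoint. By \eqref{eq:intersections}, it suffices to prove that $\widetilde L$ misses the coordinate axes.

Suppose that $p\in\widetilde L$ lies on the $w_1$-axis; the other axes are treated in the same way. After applying an element of $G$, we may assume that $p\in\Lambda$. Then $p\in M_1$ by Lemma~\ref{lem:contact}. The involutions $R_1s_2$ and $R_1s_3$ fix $p$ and have $\epsilon=1$. They preserve orientation, so each acts on $T_p\widetilde L$ as $\pm\mathrm{Id}$. Their product $s_2s_3$ acts as $-\mathrm{Id}$, since the Legendrian plane $T_p\widetilde L$ lies in $\{w_1=0\}$. Thus one of the two has differential $\mathrm{Id}$ at $p$. Being an isometry, it fixes a neighborhood of $p$ in $\widetilde L$. This contradicts \eqref{eq:nofixed}, because the sheets are dense.
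\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Propositions~\ref{prop:cycle} and~\ref{prop:smooth} show that $\widetilde L$ is a smooth closed embedded special Legendrian surface satisfying (i).

By Lemma~\ref{lem:sheets}, $\overline\Sigma$ is a smooth compact surface with boundary and with interior $\Sigma$. Since $\Sigma$ is a connected open subset of a sphere with first Betti number $5$, the surface $\overline\Sigma$ has genus zero and six boundary circles. These circles lie in $K_1\cup K_2\cup K_3$. Each of the six components of this set meets $\overline\Sigma$, since otherwise it would be both open and closed in $\Lambda$. Hence each component contains exactly one boundary circle. Along a circle in $K_j$, the reflection $R_j$ reverses the conormal, so the conormal is orthogonal to $M_j$. This proves (iii).

The connected set $\overline\Sigma$ meets $R_j\overline\Sigma$ for each $j$, and the reflections $R_j$ generate $G/E$. Therefore $\widetilde L$ is connected. Removing disjoint circles does not change its Euler characteristic, so Lemmas~\ref{lem:contact} and~\ref{lem:sheets} give
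\[
 \chi(\widetilde L)=6\chi(\Sigma)=-24.
\]
Thus $\widetilde L$ has genus $13$. Finally, $\epsilon(s_1s_2s_3)=-1$, so $w\mapsto-w$ reverses its orientation. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Z_6$ acts freely on $\widetilde L$. The Hopf map induces an isometric minimal Lagrangian immersion $\widetilde L/\Z_6\to\CP^2$, which is injective by Theorem~\ref{thm:lift}(i). Its image $L$ is therefore a smooth closed connected embedded minimal Lagrangian surface, with
\[
 \chi(L)=\tfrac16\chi(\widetilde L)=-4,\qquad\cA(L)=\tfrac16\cA(\widetilde L)=4\pi m<4\pi.
\]
The covering surface $\widetilde L$ is connected and has an orientation reversing deck transformation, so $L$ is non-orientable. By the classification of surfaces, $L$ is the connected sum of six projective planes.
\end{proof}

By Lemma~\ref{lem:sheets}, the sets $\overline\Sigma$, $\zeta\overline\Sigma$ and $\zeta^2\overline\Sigma$ are pairwise disjoint. Hence $\Pi(\overline\Sigma)\cong\overline\Sigma/\{\pm1\}$ is the projective plane with three holes described after Theorem~\ref{thm:lift}.

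\begin{proof}[Proof of Corollary~\ref{coro:higher}]
The group $\pi_1(L)$ contains a nonabelian free group because $\chi(L)<0$. This settles the case $n=2$. Let $n\ge3$. The Hopf fibers are geodesics, so $N=\Pi^{-1}(L)$ is an embedded minimal submanifold of $S^5$. It is also Lagrangian in $\C^3$. Consider
\[
 \widehat N=\Bigl\{\frac1{\sqrt{n+1}}\bigl(\sqrt3\,w,z_1,\dots,z_{n-2}\bigr):\ w\in N,\ |z_1|=\dots=|z_{n-2}|=1\Bigr\}\subset S^{2n+1}.
\]
This product is Lagrangian in $\C^{n+1}$ and invariant under the Hopf action. Its position vector $X$ satisfies $\Delta_{\widehat N}X=-(n+1)X$, as one checks on each factor. Hence $\widehat N$ is minimal in $S^{2n+1}$. Its quotient is a closed connected embedded minimal Lagrangian submanifold of $\CP^n$, diffeomorphic to $N\times(S^1)^{n-3}$. The fundamental group of this quotient maps onto $\pi_1(L)$, so it contains a nonabelian free group.
\end{proof}

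\end{document}
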